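# Boundaries that remember hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic group $H$ is recorded by the topology of the boundary of a larger hyperbolic group $G$. In dimension $\max(1,\dim\partial H)$ one can arrange that every hyperbolic group with the same boundary as $G$ contains $H$, up to finite index and finite kernel. In dimension $\max(2,\dim\partial H)$ one can arrange that $G$ is the full homeomorphism group of $\partial G$. Corollaries: some one-dimensional boundary is not the limit set of any convex cocompact Kleinian group, and some compactum is the boundary of exactly one torsion-free hyperbolic group.

**Mathematics Subject Classification (2020):** 20F67, 20F65, 54F45

## Introduction

As a topological space, the boundary of a hyperbolic group tends to forget the group. Take a uniform lattice in a thick right-angled hyperbolic building. Dymara and Osajda [DO] showed that its boundary is a universal Menger space, whatever the shape of the chamber and whatever the thickness. Only the dimension is remembered, although infinitely many quasi-isometry classes occur ([MZ]). In the same way, a random group has the Menger curve as its boundary ([DGP]).

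This loss of information has been useful in finding out which spaces are boundaries, because it lets one work with convenient groups. Low-dimensional Menger spaces, Pontryagin surfaces and many trees of manifolds have all been realised by convex cocompact Kleinian groups (cf. [DLMR], [MZ]). One might hope that some such class realises every boundary. The hope looks especially reasonable in dimension one. There, by a theorem of Kapovich and Kleiner [KK], a group that does not split over a finite or two-ended subgroup has the circle, the Sierpiński carpet or the Menger curve as its boundary.

We show that, on the contrary, any hyperbolic group can be written into the topology of a boundary, at the least possible cost in dimension.

**Main Theorem.** *Let $H$ be a hyperbolic group, and let $d=\dim\partial H$.*

*(a) $H$ is a quasiconvex subgroup of a hyperbolic group $G$ with $\dim\partial G=\max(1,d)$ and with the following property. Every hyperbolic group whose boundary is homeomorphic to $\partial G$ has a subgroup that maps, with finite kernel, onto a finite-index subgroup of $H$.*

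*(b) $H$ is a malnormal quasiconvex subgroup of a hyperbolic group $G$ with $\dim\partial G=\max(2,d)$ and $\mathrm{Homeo}(\partial G)=G$.*

*In both cases $G$ is torsion-free if $H$ is.*

A group is *topologically rigid* if all homeomorphisms of its boundary come from the group. No non-elementary group with boundary of dimension less than two is topologically rigid ([KK]), so the number 2 in (b) is needed. We prove more than (b): the group $G$ can be a quotient of any given non-elementary torsion-free hyperbolic group $K$, provided the dimension is allowed to be at least $\mathrm{cd}\,K$ (Theorem 4.1).

Kapovich and Kleiner asked which spaces are boundaries of hyperbolic groups, and which groups share a given boundary ([KK, Questions A and B]). The following corollaries bear on both questions.

**Corollary 1.** *There is a one-dimensional boundary of a hyperbolic group such that every hyperbolic group with this boundary has an infinite subgroup with property (T). In particular, it is not the limit set of a convex cocompact group of isometries of any real or complex hyperbolic space, and not the boundary of a cubulated hyperbolic group. It can be chosen not to be the boundary of any residually finite hyperbolic group, and hence of any linear one.*

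**Corollary 2.** *Every hyperbolic group embeds in a hyperbolic group $G$ such that any hyperbolic group with boundary homeomorphic to $\partial G$ maps onto $G$ with finite kernel. In particular, some compactum is the boundary of exactly one torsion-free hyperbolic group.*

**Corollary 3.** *Some boundary of a hyperbolic group is homeomorphic neither to the boundary of a torsion-free hyperbolic group nor to the visual boundary of a proper CAT(0) space with a geometric group action.*

The last sentence of Corollary 1, and Corollaries 2 and 3, take as input recent preprints. These construct hyperbolic groups that are not residually finite ([OA1], [LM]) or not CAT(0) ([OA2]). The Main Theorem does not depend on them.

The closest earlier result is the topologically rigid group constructed in [KK]. Related rigidity phenomena were found by Lafont [La] for hyperbolic manifolds glued along their boundaries, and by Haïssinsky and Luo [HL] for Kleinian groups. From [KK] we take the idea of recognising spheres in a boundary and studying how they meet. Rigidifying a group by a family of subgroups goes back to Schwartz [Sch]. Our construction of quotients follows the proofs of SQ-universality ([Ol2], [De]), in the form given by Petrosyan and Sun [PS]. Lemma 5.2 is a Whitehead graph argument in the manner of Otal [Ot] and of Cashen and Macura [CM].

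The proof is based on what we call a *pattern*. This is a family of quasiconvex subgroups for which the intersections of the limit sets, taken as purely combinatorial data, encode a labelled locally finite graph. If that graph is connected, then a homeomorphism preserving the limit sets is an element of the group (Proposition 2.2). A disconnected pattern is easy to write down in a free group. In Proposition 3.1 we show that patterns survive long Dehn fillings, and in Proposition 3.2 we use two fillings to make the pattern connected and to insert $H$. It remains to force all homeomorphisms to preserve the pattern. In section 4 the limit sets are spheres, detected by Čech cohomology. In section 5 they are Cantor sets, detected by what is attached along them. The corollaries are proved in section 6.

## 1. Generalities on boundaries

General references are [BH] and [KB]. We write $\Lambda(A)$ for the limit set of a subgroup $A$ of a hyperbolic group $G$. We call $A$ *malnormal* if $A\cap gAg^{-1}=1$ for all $g\notin A$. Čech cohomology has integer coefficients. We use the following known facts.

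**(B1)** A non-elementary hyperbolic group acts minimally on its boundary, with finite kernel. It acts properly and cocompactly on the space of triples of distinct points. An element $g$ of infinite order has an attracting point $g^+$ and a repelling point $g^-$, and $g^k\to g^+$ uniformly on closed sets missing $g^-$. The pairs $(g^+,g^-)$ are dense in $\partial G\times\partial G$.

**(B2)** Let $A,B\le G$ be quasiconvex. Then $\Lambda(A)$ is equivariantly homeomorphic to $\partial A$, and it is either all of $\partial G$ or nowhere dense. The subgroup $A\cap B$ is quasiconvex, and $\Lambda(A)\cap\Lambda(B)=\Lambda(A\cap B)$. The sets $g\Lambda(A)$, $gA\in G/A$, form a *null family*: only finitely many have diameter greater than a given positive number (cf. [GMRS]).

**(B3)** ([BM]) For $k\ge1$ we have $\check H^k(\partial G)=H^{k+1}(G;\mathbf ZG)$. The dimension of $\partial G$ is the largest $k$ with $H^{k+1}(G;\mathbf ZG)\neq0$. For quasiconvex $A$ we get
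$$H^{k+1}(A;\mathbf ZG)=\bigoplus_{gA\in G/A}\check H^k(g\Lambda(A)),$$
and restriction from $G$ to $A$ corresponds to restriction from $\partial G$ to the sets $g\Lambda(A)$. Indeed, the isomorphism of [BM] is the coboundary map into the compactly supported cohomology of a Rips complex, and the inclusion of a Rips complex of $A$ into one of $G$ extends to the boundaries.

**(B4)** ([K2]) A *star amalgam* is obtained from a central group by amalgamating finitely many outer groups, each along one edge group. Suppose that the central and outer groups are hyperbolic, and that each edge group is quasiconvex on both sides and malnormal in its outer group. Then the splitting is acylindrical, the amalgam is hyperbolic, and the vertex groups are quasiconvex in it.

**(B5)** (cf. [Bo1, §1], [KK]) Let $G$ split as a finite graph of groups with quasiconvex edge groups. Each edge $e$ of the Bass–Serre tree has two *sides*. These are closed subsets of $\partial G$ with union $\partial G$ and intersection $\Lambda(G_e)$. For a vertex $v$, take the far side of each edge $e$ at $v$ and remove $\Lambda(G_e)$ from it. The resulting open sets partition $\partial G\setminus\Lambda(G_v)$. Along a ray in the tree, the diameters of the far sides tend to $0$.

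**(B6)** ([K1]) A non-elementary torsion-free hyperbolic group contains malnormal quasiconvex free subgroups of every finite rank.

**Lemma 1.1.** *In the situation of (B5), suppose that the edge groups are finite or two-ended. Let $Y\subseteq\partial G$ be an infinite continuum that stays connected after the removal of any finite set. Then $Y\subseteq\Lambda(G_v)$ for some vertex $v$.*

Proof. Since $\Lambda(G_e)$ is finite, exactly one side of each edge $e$ contains $Y$. Direct $e$ towards that side. There is no infinite directed ray, because $Y$ has positive diameter. So at some vertex $v$ all edges point to $v$, and then $Y\subseteq\Lambda(G_v)$. ◇

**Lemma 1.2.** *Let $\rho\colon\Gamma\to R$ be a homomorphism of hyperbolic groups. Suppose that the centraliser of every non-trivial element of finite order in $\Gamma$ lies in $\ker\rho$. If $\rho$ maps $W\le\Gamma$ isomorphically onto a malnormal quasiconvex free subgroup of $R$, then $W$ is malnormal and quasiconvex in $\Gamma$.*

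Proof. The map $\rho$ is Lipschitz and $\rho(W)$ is undistorted. So $W$ is undistorted, that is, quasiconvex.

Suppose that $1\neq w\in W$ and $gwg^{-1}\in W$. Then $\rho(g)=\rho(u)$ for some $u\in W$. Put $h=u^{-1}g\in\ker\rho$. The elements $hwh^{-1}$ and $w$ of $W$ have the same image under $\rho$, so $h$ commutes with $w$. The group $\langle w\rangle$ has finite index in the centraliser of $w$ and meets $\ker\rho$ trivially. Hence $h$ has finite order. Since $w\notin\ker\rho$, the assumption gives $h=1$. Thus $g\in W$. ◇

## 2. Patterns

Fix an integer $m\ge4$. Choose a finite set $I$ of *colours*, covered by subsets $Q_1,\dots,Q_m$, so that:

- any two of the subsets share exactly three colours;
- no colour belongs to three of the subsets;
- $|Q_v|=3(m-1)+v$.

Let $\Gamma$ be a hyperbolic group, and let $(M_i)_{i\in I}$ be torsion-free quasiconvex subgroups. We define a graph $\mathcal G(\Gamma)$. Its vertex set is the disjoint union of the coset spaces $\Gamma/M_i$, and the vertices in $\Gamma/M_i$ have colour $i$. Two distinct vertices are adjacent if their stabilisers intersect non-trivially. For $x=gM_i$ we put $\Lambda_x=g\Lambda(M_i)$. By (B2), distinct vertices $x,y$ are adjacent exactly when $\Lambda_x\cap\Lambda_y\neq\emptyset$.

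**Definition.** The family $(M_i)$ is a *pattern* if there are cliques $C_1,\dots,C_m$ in $\mathcal G(\Gamma)$ and elements $t_{vw}\in\Gamma$ $(1\le v,w\le m)$, with $t_{vv}=t_{1v}=t_{v1}=1$, such that:

**(P1)** $C_v$ consists of one vertex of each colour from $Q_v$;

**(P2)** every finite clique is contained in a translate of some $C_v$;

**(P3)** $C_v\cap gC_w$ has at least three vertices if and only if $g=t_{vw}$.

The pattern is *connected* if the elements $t_{vw}$ generate $\Gamma$.

### 2.1. Rigidity

**Lemma 2.1.** *For any pattern, three distinct vertices have trivial common stabiliser. No point lies in three of the sets $\Lambda_x$, and no $\Lambda_x$ is contained in $\Lambda_y$ for $y\neq x$. Each $\Lambda_x$ is nowhere dense, and $\Gamma$ acts faithfully on $\partial\Gamma$.*

Proof. Three vertices fixed by some $h\ne1$ form a clique. After a translation they lie in some $C_v$, and (P3) gives $h=t_{vv}=1$, a contradiction. By (B2), no point lies in three of the sets.

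If $\Lambda_x\subseteq\Lambda_y$ and $x\neq y$, then $x$ and $y$ lie in a clique with a third vertex $z$. A point of $\Lambda_x\cap\Lambda_z$ then lies in three of the sets, which is impossible.

In particular $\Lambda_x\neq\partial\Gamma$, so $\Lambda_x$ is nowhere dense. Finally, an element acting trivially on $\partial\Gamma$ fixes every vertex, and is therefore trivial. ◇

**Proposition 2.2.** *Let $(M_i)$ be a connected pattern in $\Gamma$. Let $f\colon\partial\Gamma\to\partial\Gamma$ be a continuous injection that maps each $\Lambda_x$ onto some $\Lambda_y$. Then $f$ is an element of $\Gamma$.*

Proof. By (P1)–(P3), the maximal cliques are the sets $gC_v$, and they are distinct for distinct pairs $(g,v)$. We call $v$ the *type* of $gC_v$. Two different maximal cliques share at most three vertices. Call them *neighbours* if they share exactly three.

The clique $gC_v$ has exactly one neighbour of each type $w\ne v$, namely $gt_{vw}C_w$, and it has no other neighbours. In the sequence
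$$gC_1,\quad gC_v,\quad gt_{vw}C_w,\quad gt_{vw}C_1$$
consecutive terms are equal or are neighbours. As the $t_{vw}$ generate $\Gamma$, any two maximal cliques are joined by a chain of neighbours.

By Lemma 2.1, the rule $f(\Lambda_x)=\Lambda_{\varphi(x)}$ defines an injective map $\varphi$ on vertices. It preserves both adjacency and non-adjacency. So it sends each maximal clique $C$ into a unique maximal clique $\Phi(C)$. If $\Phi(C)=\Phi(C')$, then $C\cup C'$ is a clique, and $C=C'$. Thus $\Phi$ is injective and sends neighbours to neighbours. It does not decrease types, because $|Q_v|$ increases with $v$.

It follows that a clique of type $m$ goes to a clique of type $m$. Its neighbours have types $1,\dots,m-1$, and they go injectively to the neighbours of the image. Since none of these types decreases, all are preserved. Every maximal clique of type less than $m$ has a neighbour of type $m$, so $\Phi$ preserves all types.

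After composing $f$ with an element of $\Gamma$ we may assume that $\Phi(C_1)=C_1$. Moving along chains of neighbours, we see that $\Phi$ is the identity.

Put $Y=\bigcup_{x\in C_1}\Lambda_x$. This is a proper closed subset of $\partial\Gamma$, and $f(gY)\subseteq gY$ for all $g$. If $g$ has infinite order and $g^-\notin Y$, then the sets $g^kY$ converge to $g^+$. Hence $f(g^+)=g^+$. Such points $g^+$ are dense by (B1), so $f$ is the identity. ◇

### 2.2. Construction

Let $B$ be the complete graph on $\{1,\dots,m\}$, with a loop $a_{v,\{i,j\}}$ added at $v$ for every two-element subset $\{i,j\}$ of $Q_v$. For a colour $i$, let $B_i\subseteq B$ be the connected subgraph consisting of:

- the one or two vertices $v$ with $i\in Q_v$;
- the edge joining them, if there are two;
- the loops whose labels contain $i$.

Let $F=\pi_1(B,1)$ act on the universal cover $T$ of $B$. A *lift* of $B_i$ is a component of its preimage in $T$. Let $P_i\le F$ be the stabiliser of one such lift.

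Let $t_{vw}\in F$ be the class of the path $1,v,w,1$ in the complete graph. These elements generate the fundamental group $E$ of the complete graph, which is free of rank $\binom{m-1}{2}$. Collapsing the loops gives a retraction $\rho\colon F\to E$ that kills every $P_i$.

**Lemma 2.3.** *The family $(P_i)$ is a pattern in $F$, with the elements $t_{vw}$.*

Proof. The vertices of $\mathcal G(F)$ are the lifts. Two disjoint lifts have trivial common stabiliser, because it fixes the shortest segment between them. Suppose that two distinct lifts share a vertex over $v$. Then they have different colours $i,j$, and they share a line covering $a_{v,\{i,j\}}$. So two lifts are adjacent exactly when they intersect.

For a vertex $p$ of $T$, let $C(p)$ be the clique of all lifts through $p$. If $p$ lies over $v$, then $C(p)$ has one member of each colour from $Q_v$. By the Helly property of trees, every finite clique lies in some $C(p)$.

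Suppose that $p\neq p'$ and that $C(p)$, $C(p')$ share three lifts. These lifts contain the segment $[p,p']$. A loop of $B$ lies in only two of the $B_i$, and each $B_i$ contains at most one other edge. Hence $[p,p']$ is a single edge lying over the complete graph. Conversely, such an edge lies in three lifts.

Let $p_1$ be the base vertex, and for $v\neq1$ let $p_v$ be its neighbour over $v$. For $w\ne v$, the neighbour of $p_v$ over $w$ is $t_{vw}p_w$. So the cliques $C_v=C(p_v)$ satisfy (P1)–(P3). ◇

Now choose, for each $i$, a torsion-free hyperbolic group $M_i$ containing $P_i$ as a malnormal quasiconvex subgroup. We allow $M_i=P_i$. Let $L$ be the star amalgam of $F$ with the groups $M_i$ along the $P_i$. It is torsion-free, and it is hyperbolic by (B4). We extend $\rho$ to a retraction $L\to E$ that kills every $M_i$.

**Lemma 2.4.** *The family $(M_i)$ is a pattern in $L$, with the same elements $t_{vw}$.*

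Proof. The vertices of $\mathcal G(L)$ are the outer vertices of the Bass–Serre tree. By malnormality, no non-trivial element fixes two edges at an outer vertex. So adjacent vertices of $\mathcal G(L)$ are joined in the tree to one central vertex, and their common stabiliser is the intersection of the two edge groups.

Thus $\mathcal G(L)$ is a union of copies of $\mathcal G(F)$, one for each central vertex. Every clique lies in one copy, and two copies share at most one vertex. Properties (P1)–(P3) now follow from Lemma 2.3. ◇

## 3. Dehn fillings

### 3.1. Patterns survive

In this subsection $\Gamma$ is a hyperbolic group and $W$ is a malnormal quasiconvex free subgroup. Thus $\Gamma$ is hyperbolic relative to $W$ ([Bo2]). Let $N_j$ be normal subgroups of $W$ such that the quotients $W_j=W/N_j$ are hyperbolic and each non-trivial element lies in only finitely many $N_j$. Put $\Gamma_j=\Gamma/\langle\!\langle N_j\rangle\!\rangle$. We denote images in $\Gamma_j$ by bars.

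Let $X$ and $X_j$ be the cusped spaces of $(\Gamma,W)$ and $(\Gamma_j,W_j)$, built from one finite generating set ([GM]). They are locally finite graphs containing the Cayley graphs. The following facts are known.

**(D1)** ([Os2], [GM]) For large $j$, the group $W_j$ embeds in $\Gamma_j$, and $\Gamma_j$ is hyperbolic. Any given finite subset of $\Gamma$ maps injectively to $\Gamma_j$ for large $j$.

**(D2)** ([GMS, Lemma 2.16]) There is a $\delta$ such that $X_j$ is $\delta$-hyperbolic for all large $j$.

**(D3)** ([PS], algebraic excision) For large $j$ and every $\Gamma_j$-module $U$, the map $H^*(\Gamma_j,W_j;U)\to H^*(\Gamma,W;U)$ is an isomorphism.

Fact (D3) gives a Mayer–Vietoris sequence. Since $W$ is free, this sequence shows that the natural map
$$H^k(\Gamma_j;U)\to H^k(\Gamma;U)\oplus H^k(W_j;U)\tag{1}$$
is an isomorphism for $k\ge3$.

**Proposition 3.1.** *Let $(M_i)$ be a pattern in $\Gamma$. Let $H$ be a malnormal quasiconvex subgroup that meets all conjugates of the $M_i$ trivially. Suppose that $W$ meets all conjugates of $H$ and of the $M_i$ trivially. Then, for large $j$:*

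*a) $H$ and the $M_i$ embed in $\Gamma_j$ as quasiconvex subgroups;*

*b) $(\bar M_i)$ is a pattern in $\Gamma_j$, with the elements $\bar t_{vw}$;*

*c) the sets $g\Lambda(\bar H)$, $g\bar H\in\Gamma_j/\bar H$, are disjoint from each other and from all the sets $\Lambda_x$.*

Proof. Write $|g|$ for the distance from $1$ to $g$ in the cusped space. Apart from loops and multiple edges, $X_j$ is the quotient of $X$ by the kernel of $\Gamma\to\Gamma_j$. So the norm of an element of $\Gamma_j$ is the least norm of a preimage.

We call a quantity *bounded* if it has a bound independent of $j$, and we always take $j$ large compared with such bounds. By (D1), the quotient map preserves the norms of bounded elements. Moreover:

(∗) if two bounded elements of $\Gamma$ have the same image, then they are equal.

*Step 1: proof of a).* Let $A$ be $H$ or one of the $M_i$. It is undistorted in $\Gamma$ and meets all conjugates of $W$ trivially. Hence it embeds quasi-isometrically in the relative Cayley graph ([Hr, Theorem 1.5], [Os1, Theorem 4.19]), and therefore in $X$.

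Geodesics of $A$ thus map to local quasi-geodesics in $X_j$, with fixed constants and on a scale tending to infinity with $j$. By (D2) and the local-to-global principle ([CDP, Chapter 3]), there is a $\lambda$ independent of $j$ such that
$$|\bar a|\ge\lambda^{-1}|a|_A-\lambda\qquad(a\in A).$$
Here $|a|_A$ is the word length in $A$. Elements of the kernel of $A\to\Gamma_j$ are therefore bounded, and hence trivial. The inequality also shows that $\bar A$ is undistorted in $\Gamma_j$. This proves a).

We record two further consequences. The cosets of $\bar A$ are quasiconvex subsets of $X_j$, with a bounded constant. A bounded element of $\bar A$ is the image of a bounded element of $A$. Below, a *coset* is a left coset of one of these subgroups.

*Step 2: long overlaps lift.* We claim that for every $D$ there is an $R$ with the following property. Let $g_1A_1,\dots,g_sA_s$ be cosets in $\Gamma$, with $s\le3$ and $|g_k|\le D$. Suppose that some point of $X_j$ at distance more than $R$ from $1$ is within $D$ of each $\bar g_k\bar A_k$. Then $\bigcap_k g_kA_kg_k^{-1}\neq1$.

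Indeed, a geodesic from $1$ to that point stays within a bounded distance $D'$ of each of the cosets. Mark points along its initial segment of length $R$, at spacing $2D'+1$. For each mark choose $p_k\in\bar g_k\bar A_k$ within $D'$ of it. The elements $p_1^{-1}p_k$ lie in the image of a fixed finite subset of $\Gamma$. So if $R$ is large enough in terms of $D'$, two marks give the same tuple: $p_1^{-1}p_k=(p_1')^{-1}p'_k$ for all $k$.

Then $h=p'_kp_k^{-1}$ does not depend on $k$, and it is non-trivial and bounded. The element $\bar g_k^{-1}h\bar g_k\in\bar A_k$ is the image of a bounded $a_k\in A_k$. By (∗), the non-trivial elements $g_ka_kg_k^{-1}$ coincide. This proves the claim.

*Step 3: cliques have centres.* Let $Y_1,\dots,Y_r$ be cosets in $\Gamma_j$, any two of which have infinite common stabiliser. We claim that some element of $\Gamma_j$ is at bounded distance from all of them.

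Take $y\in Y_k$ and $y'\in Y_l$. Choose $h$ in the common stabiliser with $d(y,hy)$ much larger than $d(y,y')$. The geodesics $[y,hy]$ and $[y',hy']$ come $2\delta$-close. So $Y_k$ and $Y_l$ come within a bounded distance of each other.

Now let $y_k$ be a point of $Y_k$ nearest to $1$, and number the cosets so that $|y_1|$ is largest. For any $l$, take a geodesic from $1$ to a point at bounded distance from both $Y_1$ and $Y_l$. By quasiconvexity it passes boundedly close to $y_1$ at time $|y_1|$, and it stays boundedly close to $Y_l$ from time $|y_l|$ on. As $|y_l|\le|y_1|$, the point $y_1$ is boundedly close to $Y_l$.

*Step 4: proof of b) and c).* Translate cosets as in Step 3 so that they have the form $\bar g_k\bar A_k$ with all $g_k$ bounded. The common stabiliser of two of them is infinite. So it moves $1$ to arbitrarily distant points, all of which are boundedly close to both cosets. By Step 2, any two of the cosets $g_kA_k$ have non-trivial common stabiliser in $\Gamma$.

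By our assumptions on $H$, this cannot happen for two distinct cosets one of which is a coset of $H$. Together with (B2), this gives c). It also shows that every finite clique of $\mathcal G(\Gamma_j)$ is the image of a clique of $\mathcal G(\Gamma)$. The images $\bar C_v$ are cliques by a). Hence (P1) and (P2) hold.

One direction of (P3) is inherited from $\Gamma$. For the other, write the vertices of $C_v$ as $c_{v,i}M_i$, with fixed elements $c_{v,i}$. Suppose that $\bar C_v\cap\bar g\bar C_w$ contains three vertices. These three cosets are boundedly close both to $1$ and to $\bar g$. The corresponding vertices of $C_v$ have trivial common stabiliser by Lemma 2.1. So $\bar g$ is bounded, by Step 2, and we may take its preimage $g$ to be bounded.

For each of the three colours $i$, the image of $c_{v,i}^{-1}gc_{w,i}$ is a bounded element of $\bar M_i$. By Step 1 and (∗), we get $c_{v,i}^{-1}gc_{w,i}\in M_i$. Thus $C_v\cap gC_w$ has at least three vertices, and $g=t_{vw}$. ◇

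### 3.2. Connected patterns

Let $K$ be a non-elementary torsion-free hyperbolic group. For every sufficiently large $r$, the group $K$ has generating $r$-tuples whose shortest relation is arbitrarily long ([OS]). We choose $m$ so large that this holds for $r=\binom{m-1}{2}$, the rank of $E$. Let $M_i\supseteq P_i$ be any groups as in subsection 2.2.

**Proposition 3.2.** *For every hyperbolic group $H$ there is a hyperbolic quotient $G$ of $K$ such that:*

*a) $H$ and the $M_i$ are quasiconvex subgroups of $G$, and $(M_i)$ is a connected pattern;*

*b) the sets $g\Lambda(H)$, $gH\in G/H$, are disjoint from each other and from all the sets $\Lambda_x$;*

*c) for $k\ge3$ and every $G$-module $U$, the natural map*
$$H^k(G;U)\to H^k(K;U)\oplus H^k(H;U)\oplus\bigoplus_{i\in I}H^k(M_i;U)$$
*is an isomorphism;*

*d) $H$ is malnormal, and every finite subgroup of $G$ is conjugate into $H$.*

Proof. *First filling.* We start with the group $L$ of Lemma 2.4. By Lemma 1.2, applied to $\rho\colon L\to E$, the subgroup $E$ is malnormal and quasiconvex. It meets the conjugates of the $M_i$ trivially, since they lie in $\ker\rho$.

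By the choice of $m$, there is a sequence of epimorphisms $E\to K$ whose kernels are as in subsection 3.1. Apply Proposition 3.1, with $W=E$ and with trivial $H$. We obtain a hyperbolic group $L'$ containing $K$ and the pattern $(M_i)$. In $L'$ the elements $t_{vw}$ generate $K$. The map $\rho$ descends to a retraction $\rho'\colon L'\to K$ that kills the $M_i$.

The central group and the edge groups of $L$ are free. So the Mayer–Vietoris sequence of $L$ and the isomorphism (1) give
$$H^k(L';U)=H^k(K;U)\oplus\bigoplus_iH^k(M_i;U)\qquad(k\ge3).\tag{2}$$
In particular, $L'$ has finite cohomological dimension and is torsion-free.

*Second filling.* Put $\Gamma=L'*H$, and extend $\rho'$ so that it kills $H$. The graph $\mathcal G(\Gamma)$ is a disjoint union of copies of $\mathcal G(L')$, so $(M_i)$ is a pattern in $\Gamma$. The free factor $H$ is malnormal and quasiconvex, and it meets the conjugates of the $M_i$ trivially.

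Choose $x_1,\dots,x_s\in\ker\rho'$ that generate $\Gamma$ together with $K$. By (B6), choose a malnormal quasiconvex free subgroup of $K$ with basis $e,e',k_1,\dots,k_s$. The map $\rho'$ sends
$$W=\langle e,e',x_1k_1,\dots,x_sk_s\rangle$$
isomorphically onto this subgroup. The centraliser of a non-trivial element of finite order in $\Gamma$ lies in a conjugate of $H$. So $W$ is malnormal and quasiconvex by Lemma 1.2. It meets the conjugates of $H$ and of the $M_i$ trivially, since they lie in $\ker\rho'$.

There are retractions $W\to\langle e,e'\rangle$ that are injective on any given finite set: send the remaining basis elements to sufficiently long small cancellation words in $e,e'$. Apply Proposition 3.1 to the kernels of a sequence of such retractions, and let $G=\Gamma_j$ for a large $j$.

In $G$ every $x_l$ lies in the image of $K$. Hence $K$ maps onto $G$, and the $t_{vw}$ generate $G$. This proves a) and b). Part c) follows from (1) and (2), because $\langle e,e'\rangle$ is free.

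By c), restriction $H^k(G;U)\to H^k(H;U)$ is an isomorphism for all $U$ and all sufficiently large $k$. By a theorem of Serre (see [Hu]), this implies that every non-trivial finite subgroup of $G$ fixes exactly one point of $G/H$. By b), two distinct points of $G/H$ have finite common stabiliser. This proves d). ◇

## 4. Marking by spheres

Part (b) of the Main Theorem is the case of the following theorem in which $K$ is free.

**Theorem 4.1.** *Let $H$ be a hyperbolic group, let $K$ be a non-elementary torsion-free hyperbolic group, and let $n\ge\max(2,\dim\partial H,\mathrm{cd}\,K)$. Then $K$ has a hyperbolic quotient $G$, containing $H$ as a malnormal quasiconvex subgroup, such that $\dim\partial G=n$ and $\mathrm{Homeo}(\partial G)=G$. If $H$ is torsion-free, so is $G$. If $n>\dim\partial H$, then every continuous injection $\partial G\to\partial G$ is an element of $G$.*

Let each $M_i$ be the fundamental group of a closed hyperbolic $(n+1)$-manifold, with $P_i$ embedded in it by (B6). Let $G$ be given by Proposition 3.2, and put $Z=\partial G$. Every $\Lambda_x$ is an $n$-sphere.

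We apply Proposition 3.2 c) with $U=\mathbf ZG$ in degrees at least $n+1$. In these degrees $K$ contributes nothing. By (B3) we get $\dim Z=n$, and restriction is an isomorphism
$$\check H^n(Z)\longrightarrow\bigoplus_x\check H^n(\Lambda_x)\ \oplus\bigoplus_{gH\in G/H}\check H^n(g\Lambda(H)).\tag{3}$$
Let $\omega_x\in\check H^n(Z)$ be a class that restricts to a generator on $\Lambda_x$ and to zero on all the other sets in (3).

**Lemma 4.2.** *The class $\omega_x$ vanishes on every closed set $S\subseteq Z$ that does not contain $\Lambda_x$.*

Proof. The attracting points of elements of the stabiliser of $x$ are dense in $\Lambda_x$. Choose such an element $g$ with $g^+\notin S$. Since (3) is injective, $g^*\omega_x=\pm\omega_x$.

By the continuity of Čech cohomology, $\omega_x$ vanishes on some closed neighbourhood of the point $g^-$. For large $k$ this neighbourhood contains $g^{-k}S$. So $\omega_x$ vanishes on $g^{-k}S$, and hence on $S$. ◇

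Proof of Theorem 4.1. The action of $G$ on $Z$ is faithful by Lemma 2.1. By Proposition 2.2 it suffices to show that the maps in question send each $\Lambda_x$ onto some $\Lambda_y$. We will use the fact that an $n$-sphere is not homeomorphic to a proper subset of itself.

Let $f$ be a homeomorphism of $Z$. The class $(f^{-1})^*\omega_x$ is non-zero, so it is non-zero on one of the sets in (3). By Lemma 4.2, that set contains $f(\Lambda_x)$. Thus, for every $x$, either $f(\Lambda_x)=\Lambda_y$ for some $y$, or $f(\Lambda_x)$ lies in some $g\Lambda(H)$.

Suppose that the second case occurs for one vertex. By Proposition 3.2 b), it occurs for all adjacent vertices, with the same set $g\Lambda(H)$. The graph $\mathcal G(G)$ is connected, as the proof of Proposition 2.2 shows. So $f$ maps the dense set $\bigcup_x\Lambda_x$ into the proper closed subset $g\Lambda(H)$. This is impossible, and the first case always holds.

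Now let $n>\dim\partial H$, and let $f$ be a continuous injection. By (3), the classes $\omega_y$ generate $\check H^n(Z)$. Since $\dim Z=n$, restriction from $\check H^n(Z)$ to $\check H^n(f(\Lambda_x))=\mathbf Z$ is onto. So some $\omega_y$ is non-zero on $f(\Lambda_x)$. By Lemma 4.2 we have $\Lambda_y\subseteq f(\Lambda_x)$, and the two spheres are equal. ◇

## 5. Marking in dimension one

In this section we prove part (a) of the Main Theorem.

Let $K$ be a torsion-free hyperbolic group of cohomological dimension 2 with property (T) ([Z]). Apply Proposition 3.2 with $M_i=P_i$, and call the resulting group $A$. It contains $H$ and the connected pattern $(P_i)$ of free groups. By Proposition 3.2 c) and (B3), we have $\dim\partial A\le\max(1,\dim\partial H)$.

The group $A$ is infinite and has property (T). So it does not split and is not virtually Fuchsian. Hence $\partial A$ is a locally connected continuum without local cut points ([BM], [Sw], [Bo1]). In particular, it stays connected after the removal of any finite set. It also contains $\partial H$, so the inequality above is an equality.

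We now build $G$. Let $V$ be the free product of $A$ with infinite cyclic groups $\langle a_i\rangle$, $i\in I$. The subgroup $F_i=P_i*\langle a_i\rangle$ is free and quasiconvex in $V$. Extend a basis of $P_i$ by $a_i$. Let $w_i\in F_i$ be a cyclically reduced word that contains every reduced word of length 3 in this basis.

Let $S_i$ be the fundamental group of a closed hyperbolic surface, and let $c_i$ generate a maximal cyclic subgroup of $S_i$. Define $G$ as the star amalgam of $V$ with the groups $S_i$ along $w_i=c_i$.

By (B4), $G$ is hyperbolic, and all the subgroups named above are quasiconvex in it. It is torsion-free if $H$ is. The Mayer–Vietoris sequence gives $H^k(G;\mathbf ZG)=H^k(A;\mathbf ZG)$ for $k\ge3$. Thus $Z=\partial G$ has dimension $\max(1,\dim\partial H)$. We identify $\partial A$ with $\Lambda(A)\subseteq Z$.

**Lemma 5.1.** *Every homeomorphism of $Z$ permutes the translates of $\Lambda(A)$.*

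Proof. Let $Y\subseteq Z$ be an infinite continuum that stays connected after the removal of any finite set. By Lemma 1.1, it lies in a translate of $\Lambda(V)$ or of some $\Lambda(S_i)$. The second case is impossible, because $\Lambda(S_i)$ is a circle. Applying Lemma 1.1 to the free product $V$, we see that $Y$ lies in a translate of $\Lambda(A)$.

The translates form a null family, so none properly contains another. They are therefore exactly the maximal continua of this kind. ◇

Recall that two points lie in the same *quasi-component* of a space if every locally constant function takes the same value at both.

**Lemma 5.2.** *The set $\Lambda(F_i)\setminus\Lambda(P_i)$ lies in one quasi-component of $Z\setminus\Lambda(A)$.*

Proof. This set misses $\Lambda(A)$, because $F_i\cap A=P_i$. Let $\psi$ be a locally constant function on $Z\setminus\Lambda(A)$.

For $u\in F_i$ we have $uS_iu^{-1}\cap V=u\langle w_i\rangle u^{-1}$, and this group meets $A$ trivially. So the circle $u\Lambda(S_i)$ misses $\Lambda(A)$. It follows that $\psi$ takes the same value at the two ends of the axis of $uw_iu^{-1}$.

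Let $T_i$ be the Cayley tree of $F_i$, and let $T'_i$ be the subtree spanned by $P_i$. For an edge $e$ outside $T'_i$, let $O(e)$ be the set of ends that $e$ separates from $T_i'$. These sets are compact and open in $\Lambda(F_i)$, and their union is $\Lambda(F_i)\setminus\Lambda(P_i)$. By the choice of $w_i$, every reduced path of length at most 3 in $T_i$ lies on the axis of a conjugate of $w_i$.

We claim that $\psi$ is constant on each $O(e)$. If not, then by compactness there is an edge $e$ such that $\psi$ is not constant on $O(e)$ but is constant on $O(e')$ for every edge $e'$ immediately following $e$. Any two of the following edges form a reduced path, and so lie on an axis. Hence the constants agree, a contradiction.

Finally, take two edges that leave $T'_i$ from the same vertex or from adjacent vertices. They lie on a reduced path of length at most 3, so $\psi$ has the same value on the corresponding sets. As $T'_i$ is connected, $\psi$ is constant on $\Lambda(F_i)\setminus\Lambda(P_i)$. ◇

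**Proposition 5.3.** *If a homeomorphism of $Z$ preserves $\Lambda(A)$, then its restriction to $\Lambda(A)$ is an element of $A$.*

Proof. By the *trace* of a quasi-component of $Z\setminus\Lambda(A)$ we mean the intersection of its closure with $\Lambda(A)$.

The group $G$ is also the star amalgam of $A$ with the groups $F_i*_{w_i=c_i}S_i$ along the $P_i$. In the Bass–Serre tree of this splitting, the edges at the vertex $A$ correspond to the vertices $x$ of $\mathcal G(A)$. The limit sets of their stabilisers are the sets $\Lambda_x$. By (B5), each quasi-component lies in the far side of one such edge. So every trace is contained in some $\Lambda_x$.

On the other hand, $\Lambda(P_i)$ lies in the closure of $\Lambda(F_i)\setminus\Lambda(P_i)$. By Lemma 5.2, every $\Lambda_x$ is therefore contained in a trace. In view of Lemma 2.1, the sets $\Lambda_x$ are exactly the maximal traces. The homeomorphism permutes them, and Proposition 2.2 applies. ◇

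Proof of the Main Theorem (a). Let $\Gamma$ be a hyperbolic group with boundary homeomorphic to $Z$. We let it act on $Z$. By Lemma 5.1 it permutes the translates of $\Lambda(A)$. Let $\Gamma_0$ be the stabiliser of $\Lambda(A)$.

Proposition 5.3 and Lemma 2.1 give a homomorphism $\theta\colon\Gamma_0\to A$. Its kernel is finite, because $\Gamma$ acts properly on triples.

Choose a compact set $\mathcal K$ of triples whose $\Gamma$-translates cover the space of triples of $Z$. The $\Gamma$-orbit of $\Lambda(A)$ is a null family. So only finitely many of its members, say $\gamma_1\Lambda(A),\dots,\gamma_r\Lambda(A)$, contain a triple from $\mathcal K$. Every triple in $\Lambda(A)$ can then be moved by $\Gamma_0$ into the compact set $\bigcup_l\gamma_l^{-1}\mathcal K$.

Thus $\theta(\Gamma_0)$ acts cocompactly on the triples of $\partial A$. Since $A$ acts on them properly, $\theta(\Gamma_0)$ has finite index in $A$. The required subgroup of $\Gamma$ is $\theta^{-1}(H)$. ◇

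## 6. Proofs of the corollaries

Proof of Corollary 1. Carry out the construction of section 5 for any $H$ with $\dim\partial H\le1$. The group $\Gamma_0$ maps with finite kernel onto a finite-index subgroup of $A$. So it is infinite and has property (T). Such a group cannot act properly on a real or complex hyperbolic space, or on a CAT(0) cube complex.

For the last assertion, let $H$ be a hyperbolic group of cohomological dimension 2 that is not residually finite ([LM]). Residual finiteness passes to subgroups, to quotients by finite normal subgroups, and to finite-index overgroups. So $\Gamma$ is not residually finite. By Malcev's theorem it is not linear. ◇

Proof of Corollary 2. Let $J$ be a torsion-free hyperbolic group that is not residually finite ([OA1]). The intersection $J_0$ of its finite-index subgroups is non-trivial and normal, and hence non-elementary. By [Ol1], the group $J$ has a non-elementary torsion-free hyperbolic quotient $K$ onto which $J_0$ maps. Then $K$ has no proper finite-index subgroups.

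Apply Theorem 4.1 to $K$ and the given group. The resulting group $G$ has no proper finite-index subgroups either. A hyperbolic group $\Gamma$ with the same boundary maps to $\mathrm{Homeo}(\partial G)=G$ with finite kernel. The image acts cocompactly on triples. So it has finite index in $G$, and therefore equals $G$.

If the given group is torsion-free, then so is $G$, and every torsion-free $\Gamma$ as above is isomorphic to $G$. ◇

For the last corollary we need a lemma.

**Lemma 6.1.** *Let $G$ be a non-elementary hyperbolic group with $\mathrm{Homeo}(\partial G)=G$. Suppose that $\Gamma$ acts geometrically on a proper CAT(0) space $X$ whose visual boundary is homeomorphic to $\partial G$. Then $\Gamma$ is hyperbolic.*

Proof. Let $N$ be the kernel of $\Gamma\to\mathrm{Homeo}(\partial X)=G$. Every point of $X$ is uniformly close to a geodesic ray from a fixed base point ([GO]). An element $\gamma\in N$ moves each such ray to an asymptotic ray. By convexity of the distance function, $\gamma$ has bounded displacement. Hence its conjugacy class is finite.

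Suppose that $\gamma$ has infinite order. Its minimal set splits as $Y\times\mathbf R$. This set is coarsely dense in $X$, since the centraliser of $\gamma$ has finite index. Then $\partial X$ is a suspension and has uncountably many homeomorphisms, a contradiction. So $N$ is a torsion group. The group $\Gamma$ has finitely many conjugacy classes of torsion elements, and those contained in $N$ are finite. Thus $N$ is finite, and $\Gamma$ acts properly on the triples of $\partial X$.

Suppose that $X$ contains a flat plane, and fix three points of its boundary circle. Let $p_k$ tend to infinity in the plane, and choose $\gamma_k\in\Gamma$ so that the points $\gamma_kp_k$ stay in a compact set. A subsequence of the translated planes converges to a flat plane. The images of our triple then converge to a triple of distinct points, which contradicts properness. By the Flat Plane Theorem ([BH]), $X$ is hyperbolic. ◇

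Proof of Corollary 3. Let $H_0$ be a hyperbolic group with no geometric action on a proper CAT(0) space ([OA2]). Put $H=H_0\times\langle\tau\rangle$, where $\tau$ has order 2. Let $G$ be obtained from $H$ as in the proof of Corollary 2. A torsion-free hyperbolic group with boundary $\partial G$ would be isomorphic to $G$, which contains $\tau$.

Suppose that $\Gamma$ and $X$ are as in Lemma 6.1. Then $\Gamma$ is hyperbolic with boundary $\partial G$, so $\Gamma/N=G$ for a finite normal subgroup $N$. The group $G$ acts geometrically on the fixed set of $N$, which is a proper CAT(0) space. The centraliser of $\tau$ in $G$ acts geometrically on the fixed set of $\tau$ in that space ([Ru]). By malnormality, this centraliser is $H$. So $H_0$ acts geometrically on a proper CAT(0) space, a contradiction. ◇
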